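\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\M{\mathcal{M}}
\def\A{\mathcal{A}}
\def\Cc{\mathcal{C}}
\def\eps{\varepsilon}
\def\loc{\mathrm{loc}}
\def\Re{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Zeros of high derivatives: an exact criterion]{When the zero distribution of polynomials determines that of their high derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_n$ be polynomials of degree $n$ whose zeros have a compactly supported limiting distribution $\mu$, and let $k_n/n\to t\in(0,1)$. We give a necessary and sufficient condition on $\mu$ and $t$ for the zeros of $P_n^{(k_n)}$ to have the same limiting distribution for all such sequences. No regularity of $\mu$ is assumed. For piecewise smooth measures the condition reduces to a test on the boundary values of the Cauchy transform. It fails for all small $t$ whenever $\mu$ has a positive density along a closed curve. For rotation invariant $\mu$ we determine every possible limit. The main tool is a characterization of the triples of subharmonic functions that are limiting potentials of three polynomials with sum zero.
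\end{abstract}
\maketitle

\section{Introduction}

The Gauss--Lucas theorem confines the zeros of the derivatives of a polynomial, but says little about their distribution. Pemantle and Rivin \cite{PR} conjectured that for i.i.d.\ zeros the critical points have the same limiting distribution as the zeros, and Kabluchko \cite{Ka} proved it. Byun, Lee and Reddy \cite{BLR} obtained this for derivatives of any fixed order in several models, including 2D Coulomb gases. For i.i.d.\ zeros, Zhu \cite{Zh} has reached all orders $o(n)$. The polynomials $z^n-1$ show that the statement can fail for deterministic sequences. For the first derivative such failures were studied by Totik \cite{To} and Eremenko \cite{Er}.

After about $tn$ differentiations the distribution itself moves. For rotation invariant measures its evolution was predicted by O'Rourke and Steinerberger \cite{OS} and by Hoskins and Kabluchko \cite{HK}. The prediction was proved for i.i.d.\ zeros by O'Rourke \cite{OR} and Jalowy \cite{Ja}, and for certain deterministic configurations in \cite{NV,HP}. Powers of a fixed polynomial were treated by the saddle point method in \cite{BHS}.

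The closest earlier work is that of Hall and Vu \cite{HV} on the parallel problem for the heat flow. They show that if the Cauchy transform of $\mu$ is Lipschitz, then the limit depends only on $\mu$ and is given by a minimum--maximum over contours. They note that this universality fails for the uniform measure on a circle, and suggest that it holds under weaker assumptions than theirs. They also report a preprint of Chandler which treats repeated differentiation by contour integration. We know that preprint only from their account.

Thus there are sufficient conditions for universality, and there are special counterexamples. Our first aim is to find the exact boundary between the two, for every compactly supported $\mu$ (Theorem~\ref{main}). Our second aim is to describe the side on which universality fails (Theorems~\ref{curves}--\ref{radial}). Failure turns out to need no symmetry at all. We claim no novelty for the contour formula \eqref{V} below, which is the analogue of the one in \cite{HV}.

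\subsection{Symbols and notation}

Throughout, $\mu$ is a compactly supported probability measure on $\C$, and $k=k_n$ are integers with $k_n/n\to t\in(0,1)$. We write $\D(z,r)$ for an open disk, $\D_r=\D(0,r)$, $dm$ for area, and $\M(P)$ for the empirical measure of the zeros of $P$. Put
$$u(w)=\int\log|w-x|\,d\mu(x),\qquad \Cc(w)=2\partial u(w)=\int\frac{d\mu(x)}{w-x},$$
and let $\A$ be the finite set $\{z:\mu(\{z\})\ge t\}$. Subharmonic functions are not identically $-\infty$ unless we say otherwise.

A sequence $(P_n)$ is \emph{$\mu$-distributed} if $\deg P_n=n$ and $\M(P_n)\to\mu$ weakly. We always normalize it so that $\frac1n\log|P_n|\to u$ in $L^1_\loc$. To do so, use the factor $1-w/x$ instead of $w-x$ for the $o(n)$ zeros $x$ outside a large disk. Set $Q_n=P_n^{(k)}/k!$. A \emph{limit potential} is a subsequential $L^1_\loc$ limit of $\frac1n\log|Q_n|$ for some $\mu$-distributed sequence.

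A \emph{contour around $z$} is a compact set $\Lambda$ such that $z$ lies in a bounded component of $\C\setminus\Lambda$. Define
\begin{equation}\label{V}
F_z(w)=u(w)-t\log|w-z|,\qquad V(z)=\inf_\Lambda\max_\Lambda F_z .
\end{equation}
Every neighborhood of a contour contains a Jordan polygon around $z$. Since $u$ is upper semicontinuous, such polygons give the same infimum. The function $V$ is upper semicontinuous as well.

\begin{definition}[Balanced triple, splitting]
Three subharmonic functions are \emph{balanced} if at every point at least two of them attain their maximum. We say that $u$ \emph{splits at $z$} if there is a balanced triple $(u,\tau,\rho)$ on $\C$ and a number $t'>t$ with
$$\tau(w)\le t\log|w|+O(1)\quad(w\to\infty),\qquad \rho(w)\le t'\log|w-z|+O(1)\quad(w\to z).$$
\end{definition}

In other words, the Riesz measure of $\tau$ has total mass at most $t$, while that of $\rho$ has an atom of mass greater than $t$ at $z$. For the uniform measure on the unit circle, $\tau=0$ and $\rho=\log|w|$ give a splitting at $0$.

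\subsection{Results}

Our main result is a dichotomy. At a given point, either every sequence produces the same potential, or some sequence puts a positive proportion of the zeros of the derivative exactly at that point.

\begin{thm}\label{main}
The function $V$ is the largest limit potential. Put $\mu_t=\Delta V/(2\pi(1-t))$. For $z\notin\A$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item Some limit potential $v$ satisfies $v(z)<V(z)$.
\item For some $\eps>0$ and some $\mu$-distributed sequence, $P_n^{(k_n)}$ has a zero of order at least $\eps n$ at $z$ for all large $n$.
\item $u$ splits at $z$.
\end{enumerate}
The set $\Omega$ of these points is open. If $\Omega=\emptyset$, then $\M(P_n^{(k_n)})\to\mu_t$ for every $\mu$-distributed sequence. If $\Omega\ne\emptyset$, then uncountably many subsequential limits occur, and all of them equal $\mu_t$ outside $\overline\Omega$.
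\end{thm}

We say that $\mu$ is \emph{universal at time $t$} if $\Omega=\emptyset$. The passage from (c) to (b) rests on the following theorem, which does not involve derivatives.

\begin{thm}\label{lift}
Let $u_1,u_2,u_3$ be subharmonic on $\C$. There are polynomials with $f_{1,N}+f_{2,N}+f_{3,N}=0$ and $\frac1N\log|f_{i,N}|\to u_i$ in $L^1_\loc$ if and only if the triple is balanced.
\end{thm}

Balanced triples are familiar from the potential theoretic approach of Eremenko and Sodin to value distribution \cite{ES}. The content of Theorem~\ref{lift} is that every one of them is realized.

A splitting forces $\mu$ to have singular mass, and this gives a first use of the criterion.

\begin{cor}\label{ac}
If the singular part of $\mu$ is carried by a polar set, in particular if $\mu$ is absolutely continuous, then $\mu$ is universal at every time.
\end{cor}

For instance, for the Coulomb gases of \cite{BLR} it follows that $\M(P_n^{(k_n)})\to\mu_t$ in probability, where $\mu$ is the equilibrium measure.

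Next we make the criterion explicit when there is mass on curves. Call $\mu$ \emph{piecewise smooth} if $\mu=g\,dm+f\,ds$, where $g\ge0$ is bounded, $ds$ is arclength on a finite union $\Gamma$ of disjoint $C^2$ Jordan curves, and $f\ge0$ is H\"older continuous and locally Lipschitz off a finite set. Measures on arcs are included, since $f$ may vanish. The Cauchy transform then has continuous boundary values $\Cc_\pm$ on the two sides of $\Gamma$.

\begin{definition}[Fan point]
We call $z$ a \emph{fan point} if, on some contour around $z$, the maximum of $F_z$ equals $V(z)$ and is attained at a single point $w$, where $w\in\Gamma$ and $t/(w-z)$ is an interior point of the segment $[\Cc_-(w),\Cc_+(w)]$.
\end{definition}

\begin{thm}\label{curves}
Let $\mu$ be piecewise smooth. Every fan point lies in $\Omega$, and almost every point of $\Omega$ is a fan point. Hence $\mu$ is universal at time $t$ if and only if there is no fan point.
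\end{thm}

\begin{thm}\label{small}
Let $\mu$ be piecewise smooth. Suppose that at some point of $\Gamma$, and for some $\theta\in(0,1)$,
\begin{equation}\label{chord}
|\theta \Cc_++(1-\theta)\Cc_-|>|\Cc_+|^\theta|\Cc_-|^{1-\theta}.
\end{equation}
Then universality fails for all sufficiently small $t$. This is the case whenever $f>0$ on a whole component of $\Gamma$.
\end{thm}

So every positive Lipschitz density on the unit circle is a counterexample to universality. For the first derivative only the constant density is one. Indeed $P_n'/(nP_n)\to\Cc$ in measure, and $\Cc\neq0$ a.e.\ for every other density. Formally $\partial_tV=\log(|\nabla V|/t)$, and \eqref{chord} is the failure of Oleinik's chord condition for this equation. The name ``fan'' refers to the resulting rarefaction fan.

Finally, let $\mu$ be rotation invariant and put $S(r)=\mu(\overline{\D}_r)$. Let $A$ be the union of $\{0\}$ and the annuli
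$$r\Big(1-\frac{t}{\max(t,S(r-))}\Big)<|z|<r\Big(1-\frac t{S(r)}\Big),$$
taken over all $r>0$ with $S(r)>\max(t,S(r-))$. In this setting $\mu_t$ is the law predicted in \cite{OS,HK}, and we can list all the alternatives to it.

\begin{thm}\label{radial}
For rotation invariant $\mu$, the limit potentials are exactly the subharmonic functions $v$ with $v\le V$ on $\C$ and $v=V$ off $A$. In particular, $\mu$ is universal at time $t$ if and only if it charges no circle $|w|=r>0$ with $S(r)>t$.
\end{thm}

\section{Outline of method}

Cauchy's formula bounds every limit potential by $V$. To see when the bound is not attained, we cut the Taylor expansion of $P_n$ at a point $a$ into the terms $T_{n,a}$ of degree less than $k$ and the remainder
\begin{equation}\label{taylor}
R_{n,a}(w)=P_n(w)-T_{n,a}(w)=k\int_a^w(w-x)^{k-1}Q_n(x)\,dx .
\end{equation}
If $Q_n$ is abnormally small near $a$, the potentials of these two pieces can be modified into a splitting. Conversely, Theorem~\ref{lift} turns a splitting into polynomials whose Taylor expansions have a gap of length $\eps n$, like the gaps in Ostrowski's overconvergence theorem.

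We use the following standard facts; see \cite[Chapter 3]{Ho} for (F1) and \cite{Fu} for the last assertion of (F3).

\begin{enumerate}
\item[(F1)] Let $\phi_n$ be subharmonic and locally uniformly bounded above on a domain. A subsequence converges either in $L^1_\loc$ and a.e.\ to a subharmonic $\phi$, or locally uniformly to $\phi\equiv-\infty$. Along it, $\limsup\max_K\phi_n\le\max_K\phi$ for every compact $K$. If a subharmonic function is a.e.\ at most an upper semicontinuous one, then it is so everywhere.
\item[(F2)] Consequently, if $f_{1,n}+f_{2,n}+f_{3,n}=0$, the limits of $\frac1n\log|f_{i,n}|$ are balanced, with $-\infty$ allowed. In particular, such a limit is unchanged by adding functions that are locally $O(e^{-Ln})$ for every $L$.
\item[(F3)] A locally bounded subharmonic function lies in $W^{1,2}_\loc$, with bounds depending only on local bounds for its modulus. Its Laplacian does not charge polar sets. For any subharmonic $\phi,\psi$, we have $\Delta\max(\phi,\psi)=\Delta\phi$ on $\{\phi>\psi\}$.
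\end{enumerate}

A balanced triple stays balanced if two entries are replaced by their maxima with a common function. It also stays balanced if entries are raised without raising the maximum. We shall use both remarks freely.

We also need the Ohsawa--Takegoshi theorem for vector bundles. In one dimension the notions of semipositivity of Griffiths and Nakano agree.

\begin{lem}[\cite{Oh,GZ}]\label{OT}
Suppose a trivial holomorphic vector bundle over a disk $D$ has a smooth Hermitian metric of semipositive curvature. Then every vector $\mathbf e$ over a point of $D$ extends to a holomorphic section $f$ with $\int_D\|f\|^2dm\le K_D\|\mathbf e\|^2$, where $K_D$ depends only on $D$.
\end{lem}

\section{Controlling large values of $Q_n$ and tightness}

\begin{lem}\label{upper}
For every $\mu$-distributed sequence, the functions $\frac1n\log|Q_n|$ are precompact in $L^1_\loc$. Each limit $v$ satisfies $v\le V$, and along the corresponding subsequence $\M(Q_n)$ converges to the probability measure $\Delta v/(2\pi(1-t))$. Distinct limit potentials have distinct Laplacians.
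\end{lem}

\begin{proof}
We have $Q_n(z)=\frac1{2\pi i}\oint P_n(w)(w-z)^{-k-1}dw$. By (F1) this gives local upper bounds and $v\le V$. We claim that
\begin{equation}\label{growth}
\max_{|z|=(1-t)r}v(z)=(1-t)\log r-t\log t+o(1)\qquad(r\to\infty).
\end{equation}
The contour $|w|=r$ gives the upper bound.

For the lower bound write $P_n=\sum c_jw^j$, so that $|c_j|\le e^{Kn}$ for some constant $K$. For large fixed $r$ we have $\sup_{\D_r}u\ge\log r$. Hence some $j$ satisfies $|c_j|r^j\ge r^ne^{-o(n)}$, and necessarily $j/n\ge1-K/\log r-o(1)$. By Cauchy's estimate,
$$\max_{|z|=(1-t)r}|Q_n|\ge\binom jk(1-t)^{j-k}r^{n-k}e^{-o(n)} .$$
Moreover $\frac1n\log\big(\binom jk(1-t)^{j-k}\big)\to-t\log t$ as $n\to\infty$ and $j/n\to1$. This excludes $v\equiv-\infty$ and proves \eqref{growth}.

By \eqref{growth}, the measure $\Delta v/2\pi$ has mass $1-t$, so no mass escapes. Two limit potentials with the same Laplacian differ by a harmonic function of logarithmic growth. This function is constant, and \eqref{growth} shows that it is zero.
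\end{proof}

\begin{lem}\label{cont}
The function $V$ is finite and locally Lipschitz on $\C\setminus\A$.
\end{lem}

\begin{proof}
Let $z_0\notin\A$, and choose $\eta\in(0,1)$ with $\kappa=\mu(\D(z_0,\eta))<t$. Let $|z-z_0|<\eta/4$, and let $\Lambda$ be a Jordan polygon around $z$ at distance $d<\eta/8$ from $z$. It contains a continuum in $\overline\D(z,2d)$ of diameter at least $d$, hence of capacity at least $d/4$. Integrating $u$ against the equilibrium measure of this continuum gives
$$\max_\Lambda F_z\ge\kappa\log(d/4)+\log(\eta/2)-t\log(2d).$$
The right side tends to $+\infty$ as $d\to0$, while $V$ is locally bounded above. So only contours at distance at least some $d_0>0$ from $z$ matter in \eqref{V}. On these, $F_z$ is uniformly Lipschitz in $z$. Thus near $z_0$ the function $V$ is either Lipschitz or identically $-\infty$, and Lemma~\ref{upper} excludes the latter.
\end{proof}

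\section{Realizing balanced triples}

\subsection{Triple points}

The second assertion of the next lemma is a form of a theorem of Eremenko, Fuglede and Sodin \cite{EFS}. We include a proof by blow-up, following an idea of Tolsa and Volberg \cite{TV}.

\begin{lem}\label{triple}
Let $\alpha_1,\alpha_2,\alpha_3\ge0$ be differences of locally bounded subharmonic functions, with $\alpha_i\alpha_j=0$ for $i\ne j$. Let $Z$ be their common zero set, and put $a_i=(\Delta\alpha_i)^+|_Z$. Then each $a_i$ is singular with respect to area, and $a_1\wedge a_2\wedge a_3=0$.
\end{lem}

\begin{proof}
Put $\lambda=m+\sum|\Delta\alpha_i|$ and write $\Delta\alpha_i=\theta_i\lambda$. Let $x\in Z$ be a Lebesgue point of all the $\theta_i$ with respect to $\lambda$; this holds for $\lambda$-a.e.\ $x\in Z$. The function
$$N(r)=\frac1{2\pi}\int_0^r\lambda(\D(x,s))\frac{ds}s$$
is finite and at least $r^2/4$. Hence there are $r_j\to0$ with $N(4r_j)\le17N(r_j)$. By Jensen's formula, the mean of $\alpha_i$ on $\partial\D(x,r)$ is $(\theta_i(x)+o(1))N(r)$.

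It follows that the functions $\alpha_i(x+r_jw)/N(r_j)$ are bounded in $L^1(\D_2)$. Their Laplacians have bounded variation there, since $\lambda(\D(x,2r))\log2\le2\pi N(4r)$. Along a subsequence they converge in $L^1_\loc(\D_2)$ and a.e.\ to functions $\beta_i\ge0$. These satisfy $\beta_i\beta_j=0$ for $i\ne j$, and $\Delta\beta_i=\theta_i(x)\lambda_\infty$ for one measure $\lambda_\infty$.

If $\theta_i(x)>0$, the means on circles of radius in $(1,2)$ show that $\beta_i\not\equiv0$. Then $x$ is not a point of area density one of $Z$. This proves that $a_i$ is singular.

Suppose all three numbers $\theta_i=\theta_i(x)$ were positive. Then $\beta_1/\theta_1-\beta_2/\theta_2$ and $\beta_1/\theta_1-\beta_3/\theta_3$ are harmonic with the same nonzero positive part, so they coincide. Hence $\beta_2/\theta_2=\beta_3/\theta_3\not\equiv0$, contradicting $\beta_2\beta_3=0$.
\end{proof}

For a balanced triple put $M=\max_iu_i$ and $Z=\{u_1=u_2=u_3\}$. For $\{i,j,l\}=\{1,2,3\}$ put
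$$\check u_i=\min(u_j,u_l)=u_j+u_l-M,\qquad \sigma_i=(\Delta\check u_i)^- .$$

\begin{lem}\label{sigma}
For a locally bounded balanced triple, the measures $\sigma_i$ are carried by $Z$, mutually singular, and singular with respect to area. Moreover $\sigma_i\le\Delta u_i$.
\end{lem}

\begin{proof}
The functions $\alpha_i=M-u_i$ satisfy the hypotheses of Lemma~\ref{triple}. By (F3), on $\{\alpha_i>0\}$ we have $\Delta M=\Delta u_j$ for both indices $j\neq i$. So $\Delta\check u_1\ge0$ off $Z$. Since $\check u_1=u_2-\alpha_3=u_3-\alpha_2$, we get $\sigma_1\le a_2\wedge a_3$. Hence $\sigma_1\perp a_1$. By symmetry $\sigma_2,\sigma_3\le a_1$, which gives mutual singularity. Finally $\sigma_1\le\Delta M|_Z\le\Delta u_1+a_1$, and so $\sigma_1\le\Delta u_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{lift}}

Necessity is (F2). For sufficiency, a diagonal argument allows us to replace $u_i$ by $\max(u_i,-L)$, and so to assume that the triple is locally bounded. Fix $R$ and $\kappa\in(0,1)$. We construct holomorphic functions on $\D_R$ with sum zero and
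\begin{equation}\label{goal}
\tfrac1N\log|f_{i,N}|\to u_i+q\quad\text{in }L^1_\loc(\D_R),
\end{equation}
where $\|q\|_{L^1(\D_R)}\to0$ as $\kappa\to0$. This suffices: approximate $f_{1,N}$ and $f_{2,N}$ by Taylor polynomials within $e^{-N^2}$ on $\D_{R-1}$, and diagonalize in $\kappa$ and $R$.

\smallskip\noindent\emph{Step 1: weights.}
Put $D=\D_{R+1}$. By Lemma~\ref{sigma} there are disjoint compact sets $K_i\subset Z\cap D$ with $\sigma_i(D\setminus K_i)<\kappa$. Let $q$ be the logarithmic potential with
$$\Delta q=\sum_i\big(2\kappa\,\sigma_i|_D+\sigma_i|_{D\setminus K_i}\big).$$
Its mass is $O(\kappa)$, and it is locally bounded because $\sigma_i\le\Delta u_i$. Choose smooth functions $\chi_i:\C\to[\kappa,1]$ equal to $\kappa$ on $K_i$ and to $1$ on $K_j$ for $j\ne i$. Choose $b$ so that each $\log\chi_i+b|w|^2$ is subharmonic on $D$. Set
$$\phi_i=2N(\check u_i+q)+\log\chi_i+b|w|^2 .$$

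Let $E=\{\psi\in\C^3:\psi_1+\psi_2+\psi_3=0\}$. We claim that $H=\sum|\psi_i|^2e^{\phi_i}$ satisfies $\Delta H\ge0$ for every holomorphic map $\psi$ from an open subset of $D$ to $E$.

For smooth $\phi$ and scalar holomorphic $\psi$,
$$\Delta(|\psi|^2e^\phi)=|\psi|^2e^\phi\Delta\phi+4e^\phi|\psi'+\psi\,\partial\phi|^2\ge|\psi|^2e^\phi\Delta\phi .$$
The inequality persists when $\phi$ is a difference of bounded subharmonic functions. Indeed, the mollifications $\phi^\eps$ converge to $\phi$ boundedly at every point, and in $W^{1,2}_\loc$. For a test function $\zeta$, integration by parts gives $\int\zeta|\psi|^2e^{\phi^\eps}\Delta(\phi^\eps-\phi)\to0$, and dominated convergence handles $\int\zeta|\psi|^2e^{\phi^\eps}\Delta\phi$. Therefore
$$\Delta H\ge2N\Big(H\Delta q-\sum_i|\psi_i|^2e^{\phi_i}\sigma_i\Big).$$
Off $K_i$ we use $|\psi_i|^2e^{\phi_i}\le H$. On $K_i$ the three functions $\check u_j$ agree and $|\psi_i|^2\le2\sum_{j\ne i}|\psi_j|^2$, so $|\psi_i|^2e^{\phi_i}\le2\kappa H$. The claim now follows from the definition of $q$.

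\smallskip\noindent\emph{Step 2: extension.}
The claim is preserved by averaging over translations. So it holds on $\D_R$ with $e^{\phi_i}$ replaced by its mollification $A_i$. This says that the smooth metric $\sum A_i|\psi_i|^2$ on $\D_R\times E$ has seminegative curvature. Identify $E$ with its dual through the pairing $f_1\psi_2-f_2\psi_1$. The dual metric is then
$$\|f\|^2=\frac{\sum_iA_i|f_i|^2}{A_1A_2+A_2A_3+A_3A_1},$$
and Lemma~\ref{OT} applies to it. By normal families and Fatou's lemma, the conclusion also holds for $A_i=e^{\phi_i}$.

At a point where $u_1\le u_2=u_3$ we have $\check u_1=M$ and $\check u_2=\check u_3=u_1$. From this and the symmetric cases,
$$\|f\|^2\asymp\sum_i|f_i|^2e^{-2N(u_i+q)},$$
with constants independent of $N$ and of the point. At a point $w$ where $u_1\le u_2=u_3$, extend the vector with $\mathbf e_1=e^{N(u_1+q)(w)}$, $\mathbf e_2=e^{N(u_2+q)(w)}$ and $\mathbf e_3=-\mathbf e_1-\mathbf e_2$. Treat the other cases symmetrically. For every $w\in\D_R$ we obtain a holomorphic $f^w:\D_R\to E$ with
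$$|f_i^w(w)|\ge e^{N(u_i+q)(w)},\qquad\int_{\D_R}|f^w_i|^2e^{-2N(u_i+q)}dm=O(1)\qquad(i=1,2,3).$$

\smallskip\noindent\emph{Step 3: superposition.}
We finish as in the approximation of a single function \cite[Section 4.2]{Ho}. Choose points $w_l$ such that, for each $i$, the pairs $(w_l,(u_i+q)(w_l))$ are dense in the graph of $u_i+q$. Let $f=\sum_{l\le N}c_lf^{w_l}$, with $c_l$ independent and uniform in $\D_1$. For each $i$ and $l\le N$, the event $|f_i(w_l)|<|f_i^{w_l}(w_l)|/(2N)$ has probability at most $1/(4N^2)$. So we can fix coefficients that avoid all $3N$ events.

By the integral bound and the sub-mean value inequality, every subsequential limit of $\frac1N\log|f_i|$ is at most $u_i+q$. By (F1) it is at least $u_i+q$ at each $w_l$, and hence everywhere by upper semicontinuity. This proves \eqref{goal}. \qed

\section{Controlling small values of $Q_n$}

\subsection{From small values to a splitting}

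The remainder \eqref{taylor} is only known to vanish to order $k$, which gives an atom of mass $t$. The next lemma supplies the additional mass that a splitting requires.

\begin{lem}\label{atom}
Let $G=u-t\log|w|-c$, where $c$ is a constant. Suppose that $\max_\Lambda G\ge\delta>0$ for every contour $\Lambda$ around $0$. Then for each $r>0$ there are $\eps>0$ and a subharmonic function $\psi$ on $\C$ such that
$$0\le\psi\le G^+\ \text{ on }\{|w|>r\},\qquad\psi\le\eps\log|w|+O(1)\ \text{ near }0 .$$
\end{lem}

\begin{proof}
At infinity $G=(1-t)\log|w|+O(1)$. So the open set $E=\{|w|>r,\ G<\delta/4\}$ lies in some $\D_R$ with $R>r$. If $E$ is empty, take $\psi=\eps\log(|w|/r)$ with $\eps$ small. Otherwise let $E_j\uparrow E$ be finite unions of closed disks. Let $g_j$ be the Green function, with pole at $\infty$, of the unbounded component of $\C\setminus E_j$, extended by zero. These functions are continuous, decrease with $j$, are harmonic in $\D_r$, and are at least $\log2$ on $|w|=2R$.

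We claim that $\inf_jg_j(0)>0$. Suppose not. Then $\eps_j=1/j+\max_{|w|\le r/2}g_j\to0$ by Harnack's inequality. The function $L_j=\log(g_j+\eps_j)$ satisfies $-\Delta L_j=|\nabla L_j|^2$ off $E_j$. By mollifying $u$ we obtain smooth subharmonic functions $G_j\ge G$ on $\C\setminus\{0\}$, locally uniformly bounded above, with $G_j<\delta/4$ on $E_j$.

Let $W=\{r/2\le|w|\le2R\}$ and $W_j=W\cap\{G_j>\delta/2\}$. Fix $\zeta\in C_c^\infty(\C\setminus\{0\})$ equal to $1$ on $W$. The function $\zeta_j=\zeta\min\big(1,(4G_j/\delta-1)^+\big)$ vanishes near $E_j$ and equals $1$ on $W_j$. Test the equation for $L_j$ against $\zeta_j^2$, and apply (F3) to $G_j^+$. This gives
$$\int_{W_j}|\nabla L_j|^2dm\le4\int|\nabla\zeta_j|^2dm=O(1),\qquad \int_{W_j}|\nabla G_j|^2dm=O(1).$$

For a.e.\ $\ell$ between $\log(2\eps_j)$ and $\log\log2$, the set $\{L_j=\ell\}\cap W$ contains a smooth Jordan curve $\gamma$ around $0$. We have $\max_\gamma G_j\ge\delta$. So either $\gamma\subset W_j$, or $G_j$ passes from $\delta/2$ to $\delta$ along $\gamma$. In both cases $\int_{\gamma\cap W_j}(1+|\nabla G_j|)\,ds\ge\min(\pi r,\delta/2)$. The coarea formula now shows that
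$$\int_{W_j}|\nabla L_j|\,(1+|\nabla G_j|)\,dm\to\infty .$$
By Cauchy--Schwarz this contradicts the two bounds above, and the claim is proved.

In particular $0$ lies in the component of $\infty$ for every $j$. Let $\tilde g_j\le\tilde g_1$ be the Green function of that component with pole at $0$, extended by zero. By the claim and Harnack's inequality, there is $K$ independent of $j$ with $\tilde g_j\le Kg_j$ on $|w|=r/2$. By the maximum principle the same holds for $|w|\ge r/2$. Hence $Kg_j-\tilde g_j$ is subharmonic on $\C$.

These functions converge in $L^1_\loc$ to a subharmonic function. It vanishes on $E$, lies between $0$ and $Kg_1$ for $|w|>r$, and is at most $Kg_1+\log(|w|/r)$ in $\D_r$. A small positive multiple of it is the required $\psi$.
\end{proof}

\begin{prop}\label{upgrade}
Let $z\notin\A$, and let $(u,\tau,\rho)$ be balanced on $\C$, where $\tau$ or $\rho$ may be identically $-\infty$. Suppose that $\tau\le t\log|w|+O(1)$ at infinity, and that for some $\delta>0$
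$$\rho(w)\le V(z)-2\delta+t\log|w-z|\quad\text{near }z .$$
Then $u$ splits at $z$.
\end{prop}

\begin{proof}
Take $z=0$, and let the bound on $\rho$ hold in $\D_{2r}$. Put $h=V(0)-\delta+t\log|w|$, and apply Lemma~\ref{atom} to $G=u-h$. Define
$$(\tilde\tau,\tilde\rho)=\begin{cases}\big(\max(u,h+\psi),\ h+\psi\big),&|w|<2r,\\ \big(\max(\tau,h),\ \max(\rho,h+\psi)\big),&|w|>r.\end{cases}$$
On the overlap we have $\rho<h\le h+\psi\le\max(u,h)$, and balance gives $\max(\tau,h)=\max(u,h)$. So the two definitions agree, and $\tilde\tau,\tilde\rho$ are subharmonic.

The triple $(u,\tilde\tau,\tilde\rho)$ is plainly balanced in $\D_{2r}$. For $|w|>r$ it arises from the balanced triple $(u,\max(\tau,h),\max(\rho,h))$ by raising the last entry without raising the maximum. The growth conditions hold with $t'=t+\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{ac}}

We take $z=0$ in the three implications.

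\smallskip\noindent\emph{(a) implies (c).}
By upper semicontinuity, $v\le V(0)-2\delta$ on some $\overline\D_r$, with $\delta>0$. Cauchy's estimates show that $\frac1n\log|T_{n,0}|$ and $\frac1n\log|R_{n,0}|$ are locally uniformly bounded above. Pass to limits $\tau,\rho$ along a further subsequence. By (F2), the triple $(u,\tau,\rho)$ is balanced. Since $\deg T_{n,0}<k$, we have $\tau\le t\log|w|+O(1)$ at infinity. By \eqref{taylor}, $|R_{n,0}(w)|\le|w|^k\max_{\overline\D_r}|Q_n|$ in $\D_r$. So Proposition~\ref{upgrade} applies.

\smallskip\noindent\emph{(c) implies (b).}
By Theorem~\ref{lift} there are polynomials $f_N$, $g_N$, $f_N+g_N$ with limiting potentials $\tau$, $\rho$, $u$. At infinity $\rho\le\max(u,\tau)\le\log|w|+O(1)$, so $t'\le1$. Fix $\eps\in(0,t'-t)$, and let $\eta>0$ satisfy $t+\eps<(1-\eta)t'$. Put $N=\lfloor(1-\eta)n\rfloor$.

Let $T_n$ consist of the terms of $f_N$ of degree less than $k$. Let $R_n$ consist of the terms of $g_N$ of degree in $[k+\eps n,n)$. We estimate the three discarded parts on a fixed disk by Cauchy's inequalities on $|w|=r$. The upper limits of $\frac1n\log$ of their moduli are at most
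$$-\eta t\log r+O(1),\qquad-\eta\log r+O(1),\qquad\big((1-\eta)t'-t-\eps\big)\log r+O(1).$$
The first two bounds are for the high terms of $f_N$ and $g_N$, and hold for all large $r$. The third is for the low terms of $g_N$, and holds for all small $r$. So all three parts are locally $O(e^{-Ln})$ for every $L$.

Put $P_n=T_n+R_n+e^{-n^2}w^n$. It has degree $n$, and its $k$-th derivative vanishes at $0$ to order at least $\eps n$. By (F2), $\frac1n\log|P_n|\to(1-\eta)u$. Letting $\eta\to0$ slowly gives (b).

\smallskip\noindent\emph{(b) implies (a).}
Any limit potential $v$ of such a sequence has a Riesz atom at $0$. So $v(0)=-\infty<V(0)$, by Lemma~\ref{cont}.

\smallskip\noindent\emph{Proof of Corollary~\ref{ac}.}
Suppose that $u$ splits at $0$. Take $t<t''<t'$ and $h=t''\log|w|-L$, with $L$ so large that $\min(\tau,\rho)>h$ on a set of positive area. The triple
$$(u_1,u_2,u_3)=\big(\max(u,h-1),\ \max(\tau,h),\ \max(\rho,h)\big)$$
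is balanced and locally bounded on $\C\setminus\{0\}$. The function $\check u_1-h$ is nonzero and has compact support there, so $\sigma_1\ne0$. On $Z$ we have $u\ge h$, so $\Delta u_1=2\pi\mu$ there by (F3). By Lemma~\ref{sigma} and (F3), the measure $\sigma_1\le2\pi\mu$ is singular and does not charge polar sets. This contradicts the hypothesis.

\smallskip\noindent\emph{The remaining assertions.}
Mollify $\mu$ by radial kernels so that the potentials decrease to $u$. The corresponding functions $V_j$ decrease to $V$. The mollified potentials split nowhere, as just shown. Since (a) implies (c), $V_j$ is the only limit potential of the $j$-th measure. Hence $V$ is subharmonic, and a diagonal argument gives a $\mu$-distributed sequence $(\tilde P_n)$ with $\frac1n\log|\tilde Q_n|\to V$. By Lemma~\ref{upper}, $V$ is the largest limit potential.

The set $\Omega$ is open by (a) and Lemma~\ref{cont}. Every limit potential equals $V$ off $\Omega\cup\A$. With Lemma~\ref{upper}, this gives the statements about $\Omega=\emptyset$ and about the complement of $\overline\Omega$.

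Now let $z\in\Omega$, let $(P_n)$ be as in (b), and let $c>0$. Consider $P_n\pm e^{-cn}\tilde P_n$, with the sign chosen to keep degree $n$. By (F2) this sequence is $\mu$-distributed, and its limit potentials take the value $V(z)-c$ at $z$. By Lemma~\ref{upper}, different $c$ give different limiting measures. \qed

\section{Application to measures on curves}

We begin with a geometric consequence of (a): a single contour is optimal for a whole open set of centers. Suppose that $u:\C\to[-\infty,\infty)$ is continuous and $u(a)$ is finite. Let $I_a$ be the component of $\{F_a>V(a)\}$ containing $a$, and let $O_a$ be the unbounded component. By the maximum principle there are no others.

\begin{lem}\label{common}
Let $u$ be continuous in this sense, and let $z\in\Omega$ with $u(z)$ finite. There is a disk $B$ about $z$ such that $I_a\cap O_b=\emptyset$ for all $a,b\in B$. Moreover, there is one contour $\Lambda$ around all points of $B$ with $V(a)=\max_\Lambda F_a$ for all $a\in B$.
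\end{lem}

\begin{proof}
Work along a subsequence with limit potential $v$, where $v(z)<V(z)$. Choose $B$ so that $u$ is finite on $\overline B$ and $\max_{\overline B}v\le\min_{\overline B}V$. Put $h_a(w)=V(a)+t\log|w-a|$. For a Jordan polygon $\gamma$ around $a$, the expression
$$\frac{(w-a)^k}{2\pi i}\oint_\gamma\frac{P_n(x)\,dx}{(x-a)^k(x-w)}$$
equals $R_{n,a}(w)$ for $w$ inside $\gamma$, and $-T_{n,a}(w)$ for $w$ outside. Once $\max_\gamma F_a$ is close enough to $V(a)$, a given point of $I_a$ is inside $\gamma$ and a given point of $O_a$ is outside. Hence
$$\limsup\tfrac1n\log|R_{n,a}|\le h_a\ \text{ on }I_a,\qquad\limsup\tfrac1n\log|T_{n,b}|\le h_b\ \text{ on }O_b .$$
By \eqref{taylor},
$$P_n(w)=T_{n,b}(w)+R_{n,a}(w)+k\int_b^a(w-x)^{k-1}Q_n(x)\,dx .$$
Integrate along the segment. By the choice of $B$, the last term has exponential rate at most $\max(h_a,h_b)$. Thus $u\le\max(h_a,h_b)$ a.e.\ on the open set $I_a\cap O_b$. But $u>\max(h_a,h_b)$ there by definition, so the set is empty.

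The open sets $\bigcup_{a\in B}I_a$ and $\bigcup_{a\in B}O_a$ are therefore disjoint, and the first is bounded and contains $B$. Its boundary $\Lambda$ meets no $I_a$ and no $O_a$. So $F_a\le V(a)$ on $\Lambda$ for all $a\in B$.
\end{proof}

\subsection{Proof of Theorem~\ref{curves}}

By the Plemelj--Privalov and Calder\'on--Zygmund theorems, $u$ is Lipschitz and is $C^1$ up to each side of $\Gamma$, and $\Cc\in W^{1,p}_\loc(\C\setminus\Gamma)$ for all $p<\infty$. Off a finite set, $\Cc_\pm$ are locally H\"older of every exponent less than $1$. The two normal derivatives of $u$, taken away from $\Gamma$, add up to $2\pi f$. Since $2\partial F_z=\Cc-t/(w-z)$, the segment condition at a fan point has a simple meaning. At $w$, the tangential derivative of $F_z$ vanishes and both normal derivatives $b_\pm$ are positive.

\subsubsection{Fan points lie in $\Omega$}

Let $z$ be a fan point, with contour $\Lambda$ and maximizer $w_0$, and put $F=F_z-V(z)$. Near $w_0$ use coordinates $(\xi,y)$, where $y$ is the signed distance to $\Gamma$ and $\xi$ is the arclength from $w_0$ to the foot point. Fix $0<\eps<\frac14\min b_\pm$. Let
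$$\gamma_\pm=(b_\pm+3\eps)|y|-Ky^2\ \text{ for }\pm y>0,\qquad\gamma_\pm=0\ \text{ otherwise},$$
with $K$ so large that $\gamma_\pm$ is superharmonic on its own side near $w_0$.

Take a box $N=\{|\xi|,|y|\le\eta\}$, not containing $z$, with $K\eta<\eps$. Make it so small that on $N$ we have $|\partial_\xi F|<\eps$, the derivative of $F$ in $|y|$ is within $\eps$ of $b_\pm$ on the respective sides, and $2\pi f>b_\pm+3\eps$. Then $\gamma_\pm\ge0$, and both functions $u-\gamma_\pm$ are subharmonic inside $N$. The top and bottom edges of $N$ lie in $\{F>0\}$.

Let $U$ be the component of $\C\setminus\Lambda$ containing $z$, and let $U'$ be the union of the other components. The closed set $X=\{F\ge0\}$ meets $\Lambda$ only at $w_0$. Each point of $(X\cap N)\setminus\{w_0\}$ is joined to the top or bottom edge by a normal segment in $X\setminus\{w_0\}$.

Suppose both edges lay in $U$, or both in $U'$. Then $X$ would be the disjoint union of a compact set containing $z$ and a closed set. There would be a contour in $\{F<0\}$, contrary to \eqref{V}. So we may label the sides so that the top edge lies in $U$ and the bottom edge in $U'$. Points of $(X\cap N)\setminus\{w_0\}$ then lie in $U$ if $y\ge0$, and in $U'$ if $y\le0$. In particular $F<0$ on $(\Gamma\cap N)\setminus\{w_0\}$, and therefore
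$$F-\gamma_+-\gamma_-\le F(\xi,0)-\eps|y|<0\quad\text{on }N\setminus\{w_0\}.$$

Let $N'$ be the open box of half the size. By compactness, for small $\delta>0$:
\begin{itemize}
\item $F<-\delta$ on $\Lambda\setminus N'$, and $F-\gamma_+-\gamma_-<-\delta$ on $N\setminus N'$;
\item points of $N\setminus N'$ with $F\ge-\delta$ lie in $U$ if $y\ge0$, and in $U'$ if $y\le0$.
\end{itemize}
Put $h=V(z)-\delta+t\log|w-z|$, and define
$$(\tau,\rho)=\begin{cases}\big(\max(u-\gamma_-,h),\ \max(u-\gamma_+,h)\big)&\text{on }N,\\ \big(\max(u,h),\ h\big)&\text{on }U\setminus N',\\ \big(h,\ \max(u,h)\big)&\text{on }\C\setminus(U\cup N').\end{cases}$$
By the two properties above, the definitions agree on $N\setminus N'$, and outside $N'$ both functions equal $h$ near $\Lambda$. So $\tau$ and $\rho$ are subharmonic, and $(u,\tau,\rho)$ is balanced. Also $\tau=h$ near infinity and $\rho=h$ near $z$. Proposition~\ref{upgrade} gives $z\in\Omega$.

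\subsubsection{Almost every point of $\Omega$ is a fan point}

Take $B$ and $\Lambda$ from Lemma~\ref{common}. For a.e.\ $a\in B$ the Lipschitz function $a\mapsto\max_\Lambda F_a$ is differentiable. The maximizer $w$ is then unique, because $2\partial_aF_a(w)=t/(w-a)$ determines it.

The convex hull of the one-sided gradients of $F_a$ at $w$ contains $0$. Otherwise, pushing $\Lambda$ near $w$ in a direction of descent would lower the maximum below $V(a)$. So $a$ is a fan point unless $a=w-t/\Cc_\pm(w)$ with $w\in\Gamma$, or $a=\Phi(w):=w-t/\Cc(w)$ with $w\notin\Gamma$. Points of the first kind form a null set, since $\Cc_\pm$ have local H\"older exponent greater than $1/2$ off a finite set.

For the second kind, let $\Pi$ be the set of $w\in\Lambda\setminus\Gamma$ such that $\Cc(w)\ne0$, $\Phi(w)\in B$, and $w$ maximizes $F_{\Phi(w)}$ on $\Lambda$. Almost every $w\in\Pi$ is a density point of $\Lambda$ at which $\Cc$ is differentiable. At such a point, with $a=\Phi(w)$, the gradient of $F_a$ vanishes and the Hessian is negative semidefinite. Its trace is nonnegative, so the Hessian is zero. This means $\Cc(x)=t/(x-a)+o(|x-w|)$, and hence $D\Phi(w)=0$. The image of these points is null. Maps of class $W^{1,p}$ with $p>2$ send null sets to null sets \cite{MM}, so all of $\Phi(\Pi)$ is null. \qed

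\subsection{Proof of Theorem~\ref{small}}

Let \eqref{chord} hold at $0\in\Gamma$. Put $J=[\Cc_-(0),\Cc_+(0)]$ and $d=\Cc_+(0)-\Cc_-(0)\neq0$. By \eqref{chord}, for an interval of real $\lambda$ the function $\log|\Cc_-(0)+\theta d|-\lambda\theta$ attains its maximum over $[0,1]$ only in the interior. For all but countably many $\lambda$ the maximizer is unique. Fix such a $\lambda$, and let $p\in J$ be the corresponding point. The first and second order conditions give $\lambda=\Re(d/p)$ and $\Re\big((d/p)^2\big)\ge0$. Hence $\Re(d/p)\ne0$, and
\begin{equation}\label{support}
1-\Re(q/p)+\log|q|<\log|p|\qquad(q\in J\setminus\{p\}).
\end{equation}

As $t\to0$, the curves $\Gamma/t$ converge locally in $C^1$ to the line $\ell=\{x:\Re(d\cdot x)=0\}$. The functions $u_t(x)=(u(tx)-u(0))/t$ converge locally uniformly to $u_0(x)=\max_{q\in J}\Re(qx)$, and the gradients converge on each side. Put $\zeta=-1/p$ and $\Psi=u_0-\log|x-\zeta|$. Then $\Psi(0)=\log|p|$, and both normal derivatives of $\Psi$ at $0$ are positive.

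On each ray $x=\zeta+re^{i\varphi}$ the function $\Psi$ is convex in $r$. The minimax theorem gives
$$\inf_{r>0}\Psi=\max_{q\in J}\big(1-\Re(q/p)+\log\Re(qe^{i\varphi})\big),$$
where the logarithm of a nonpositive number is $-\infty$. By \eqref{support} this is less than $\log|p|$, except on the ray through $0$.

That ray crosses $\ell$ transversally, since $\Re(d/p)\ne0$. On it and on nearby rays, $\partial_r\Psi$ changes sign at the crossing point, which is therefore the minimizer. On all other rays the sets $\{r:\Psi<\log|p|\}$ are nonempty intervals. So a partition of unity in $\varphi$ produces a Jordan curve, star-shaped about $\zeta$, which follows $\ell$ near $0$ and on which $\Psi<\Psi(0)$ except at $0$.

For small $t$, deform this curve slightly into a Jordan curve $\Lambda_t$ that follows $\Gamma/t$ near $0$. For $\zeta'$ close to $\zeta$, the function $\Psi_t=u_t-\log|x-\zeta'|$ attains its maximum on $\Lambda_t$ only near $0$. At a maximizer the tangential derivative vanishes and both normal derivatives are positive. As in the previous proof, the maximizer $x$ is unique for a.e.\ $\zeta'$. Fix such a $\zeta'$.

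The set $\{\Psi_t>\Psi_t(x)\}$ contains short normal segments on both sides of $\Lambda_t$ at $x$. By the maximum principle, the component of the inner segment contains $\zeta'$, and that of the outer segment is unbounded. So there is a path from $\zeta'$ to $\infty$ on which $\Psi_t\ge\Psi_t(x)$, and no contour has a smaller maximum than $\Lambda_t$. Since $F_{t\zeta'}(t\,\cdot)=t\Psi_t+\mathrm{const}$, the point $t\zeta'$ is a fan point. Theorem~\ref{curves} gives the first assertion.

Now let $f>0$ on a component $\Gamma_0$ of $\Gamma$. The maximum of $u$ over the closed region bounded by $\Gamma_0$ is attained on $\Gamma_0$. At that point the tangential derivative of $u$ is zero. The derivative in the outward direction is nonnegative from inside, and larger by $2\pi f$ from outside. So $\Cc_\pm$ are distinct points of one closed ray from the origin. Then \eqref{chord} is the strict inequality between the arithmetic and geometric means. \qed

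\subsection{Proof of Theorem~\ref{radial}}

For $x>0$, the function $r\mapsto u(r)-t\log(r-x)$ on $(x,\infty)$ has right derivative $S(r)/r-t/(r-x)$. This has the sign of $r(1-t/S(r))-x$, and $r(1-t/S(r))$ increases strictly wherever it is positive. So there is a unique minimizer $r(x)$, characterized by
$$r\big(1-t/S(r-)\big)\le x\le r\big(1-t/S(r)\big).$$
The circle $|w|=r(x)$ is a contour around any $z$ with $|z|=x$, and every contour meets the outward ray from $z$. Hence
$$V(z)=u(r(x))-t\log(r(x)-x),\qquad x=|z|>0 .$$

Let $v$ be a limit potential with $v(z)<V(z)$ and $z\ne0$, and take $B$ from Lemma~\ref{common}. Suppose $a,b\in B$ lie on the same ray from the origin and $r(|a|)<r(|b|)$. Then the points of that ray with modulus just below $r(|b|)$ belong to $I_b\cap O_a$, which is impossible. So $r(\cdot)$ is constant near $|z|$, which means that $z\in A$.

Conversely, let $v\le V$ be subharmonic with $v=V$ off $A$. Its Riesz measure has compact support and mass $1-t$. So there are polynomials $Q_n$ of degree $n-k$ with $\frac1n\log|Q_n|\to v$. Define $R_n$ by the integral in \eqref{taylor} with $a=0$, so that $R_n^{(k)}/k!=Q_n$. Let $\rho$ be any subsequential limit of $\frac1n\log|R_n|$. For $x$ on the segment $[0,w)$ we have $v(x)\le V(x)\le u(w)-t\log|w-x|$. Hence $\rho\le u$ by (F1).

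Let $r>r_*:=\inf\{r\ge0:S(r)>t\}$ and $|z|=r(1-t/S(r))$. Then $z\notin A$, and Cauchy's formula gives
$$u(r)-t\log(r-|z|)=v(z)\le\max_{|w|=r}\big(\rho(w)-t\log|w-z|\big).$$
Since $\rho\le u$, this forces $\rho=u$ at $rz/|z|$. Thus $\rho=u$ for $|w|>r_*$. If $r_*=0$, take $P_n=R_n$.

If $r_*>0$, let $\tau=u$ on $\overline\D_{r_*}$ and $\tau=u(r_*)+t\log(|w|/r_*)$ outside. This function is subharmonic with Riesz mass $t$, and $\tau<u$ for $|w|>r_*$. Choose polynomials $T_n$ of degree $k-1$ with $\frac1n\log|T_n|\to\tau$. Then $\frac1n\log\max(|R_n|,|T_n|)\to u$. The mean of $\log|R_n+\lambda T_n|$ over $|\lambda|=1$ is $\log\max(|R_n|,|T_n|)$. So for some $|\lambda_n|=1$ the polynomial $P_n=R_n+\lambda_nT_n$ satisfies
$$\int_{\D_{2r_*}}\log|P_n|\,dm\ge\int_{\D_{2r_*}}\log\max(|R_n|,|T_n|)\,dm .$$
Every limit of $\frac1n\log|P_n|$ is at most $u$. It equals $u$ on $\D_{2r_*}$ by this inequality, and for $|w|>r_*$ by (F2). So $(P_n)$ is $\mu$-distributed and $P_n^{(k)}/k!=Q_n$.

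Finally, on each annulus of $A$ the function $V=u(r)-t\log(r-|z|)$ is smooth with $\Delta V>0$. Subtracting a small bump gives a limit potential different from $V$. Hence $\mu$ is universal exactly when there is no annulus. \qed

\section{Questions}

\begin{enumerate}
\item Theorem~\ref{main} decides where the limit potential is unique, but we list all limits only in the rotation invariant case. What is the list for general $\mu$?
\item Our constructions control the zeros only through their limiting distribution. Does Theorem~\ref{small} remain true if $\mu$ is carried by $\Gamma$ and every zero must lie on $\Gamma$?
\item What replaces the splitting condition for the heat flow of \cite{HV}?
\end{enumerate}

\end{document}
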